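\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title[A characterization of the Grassmann graphs]
{A characterization of the Grassmann graphs:\\ all cases with $n\neq 2D+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Grassmann graph $J_q(n,D)$, where $n\geq 2D$ and $D\geq 3$, is determined by its intersection numbers if and only if $n\neq 2D+1$. The new cases are $J_2(2D+2,D)$, $J_3(2D+2,D)$, and the graphs $J_q(2D,D)$ of small diameter.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime power. The vertices of the Grassmann graph $J_q(n,D)$ are the $D$-dimensional subspaces of $\mathbb F_q^n$, and two of them are adjacent when their intersection is a hyperplane of both. By duality we may assume $n\geq 2D$, and then the graph is distance-regular of diameter $D$.

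One step towards a classification of the distance-regular graphs of large diameter is to decide which of the known ones are determined by their intersection numbers; see the survey \cite{DKT}. For the Grassmann graphs one assumes $D\geq3$, because $J_q(n,2)$ shares its parameters with the block graphs of many other Steiner systems.

Metsch \cite{M} proved uniqueness for $n\geq 2D+\max(6-q,2)$, and Koolen, Lv and Gavrilyuk \cite{KLG} added the case $q=2$, $n=2D+3$. Uniqueness fails for $n=2D+1$, as the twisted Grassmann graphs of Van Dam and Koolen \cite{DK} show. For $n=2D$, Gavrilyuk and Koolen \cite{GK} proved uniqueness if $D\geq 9$ for $q=2$, $D\geq 8$ for $q=3$, $D\geq 7$ for $4\leq q\leq 6$, and $D\geq 6$ for $q\geq 7$. They also announced a treatment of $J_2(2D+2,D)$, but the later paper \cite{KLG} lists both $J_2(2D+2,D)$ and $J_3(2D+2,D)$ as open. Results under the extra assumption of thinness are in \cite{LTK}.

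In this paper we settle all the remaining cases: \emph{for $D\geq3$, the graph $J_q(n,D)$ is determined by its intersection numbers if and only if $n\neq 2D+1$} (Corollary \ref{final}). We work with classical parameters $(D,q,q,\beta)$. For $q=2$, Theorem \ref{main1} lowers the bound $\beta\geq 2^{D+4}-2$ in the main theorem of \cite{KLG} to $\beta\geq 2^{D+3}-2$.

For $n\geq 2D+2$ we follow the plan of \cite{M,KLG}: find large cliques, take them as lines, and apply a theorem of Ray-Chaudhuri and Sprague. We find the cliques by counting non-adjacent pairs, and this suffices for $q\geq 3$. For $q=2$ the cliques obtained in this way may be too small. The main new tool is an inequality (Theorem \ref{ineq}) which forbids maximal cliques of intermediate order. Like the Krein conditions, it comes from a tensor product of two Euclidean representations of the graph.

For $n=2D$ we start, as in \cite{GK}, from triple intersection numbers and the spectrum of the local graphs. Two new arguments then determine the local graphs for every $D\geq 3$. The first attaches to each edge a vector in the eigenspace of the smallest eigenvalue and shows that it vanishes. The second replaces the search for cliques in \cite{GK} by a divisibility argument.

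Section 2 collects the known results that we use. Section 3 finds large cliques and builds a partial linear space from them, and Section 4 proves the inequality for cliques. Sections 5 and 6 treat $n\geq 2D+2$ and $n=2D$, respectively.

\section{Definitions and preliminaries}

\subsection{Basic notation}
Graphs are finite and simple. For a vertex $x$ of a graph $G$ with vertex set $V$, let $N_i(x)$ be the set of vertices at distance $i$ from $x$, and put $N(x)=N_1(x)$ and $N[x]=N(x)\cup\{x\}$. The \emph{local graph} at $x$ is the subgraph induced on $N(x)$. We write $A$ for the adjacency matrix of $G$, and $B_x$ for the adjacency matrix of the local graph at $x$ \emph{plus the identity matrix}. Thus
\[
(B_x^2)_{yz}=|N(x)\cap N[y]\cap N[z]|\qquad(y,z\in N(x)).
\]
The all-ones vector and matrix are $\one$ and $J$. A \emph{$\mu$-graph} is the subgraph induced on the common neighbors of two vertices at distance $2$. The \emph{$s\times t$ grid} is the line graph of $K_{s,t}$. The \emph{$q$-clique extension} of a graph arises by replacing each vertex by a clique of order $q$, and joining two such cliques completely if the original vertices are adjacent.

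\subsection{Distance-regular graphs}
We use the standard notation of \cite{BCN}. Fix integers $q\geq2$ and $D\geq3$, and put
\[
[i]=1+q+\dots+q^{i-1},\qquad r=[D].
\]
From now on, $G$ is a distance-regular graph with classical parameters $(D,q,q,\beta)$, where $\beta\geq qr$. This means that
\[
b_i=(r-[i])(\beta-q[i]),\qquad c_i=[i]^2 .
\]
The graph $J_q(n,D)$ has these parameters with $\beta=[n-D+1]-1$. The valency of $G$ is $k=r\beta$, the second largest eigenvalue is $\theta_1=b_1/q-1$, and the smallest eigenvalue is $-r$ \cite[Corollary 8.4.2]{BCN}. We put
\[
w=a_1+1=\beta+q(r-1),\qquad e=c_2-1=q(q+2).
\]
So $B_x$ has row sums $w$, and two non-adjacent vertices of a local graph have at most $e$ common neighbors in it. We also put
\[
\gamma=\frac{q\theta_1}{k-\theta_1},\qquad \rho=1-\frac r{\beta+1}.
\]

\begin{lemma}\label{reps}
\begin{enumerate}[(1)]
\item There are Euclidean vectors $\hat x$ $(x\in V)$ such that $\langle\hat x,\hat y\rangle$ equals $\gamma+q$, $\gamma$, $\gamma-1$ when $x$ and $y$ are at distance $0$, $1$, $2$, respectively.
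\item Let $E$ be the orthogonal projection onto the eigenspace of $A$ for $-r$. If $x$ and $y$ are at distance $i$, then $E_{xy}=\rho u_i$, where $u_0=1$ and $u_{i+1}=-[i+1]u_i/(\beta-q[i])$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection onto the eigenspace for an eigenvalue $\theta$ has entries $u_i/\sum_j k_ju_j^2$, where $k_j=|N_j(x)|$, $u_0=1$, $u_1=\theta/k$ and $c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta u_i$ \cite[Section 4.1]{BCN}. For $\theta=\theta_1$ the recurrence gives $u_1-u_2=(1-u_1)/q$, and (1) follows by rescaling.

The sequence in (2) satisfies the recurrence for $\theta=-r$. The numbers $T_i=k_iu_i^2$ satisfy $T_{i+1}(\beta+1-[i+1])=T_i(r-[i])$. Summing over $i$ gives $(\beta+1-r)\sum_iT_i=\beta+1$, which proves (2).
\end{proof}

Let $C$ be a clique of order $c+1$ with characteristic vector $\chi$. For $z\notin C$, let $\phi(z)$ be the number of neighbors of $z$ in $C$. Lemma \ref{reps}(2) gives
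\begin{equation}\label{Echi}
(E\chi)_z=
\begin{cases}
\rho\,(1-c/\beta) & \text{if } z\in C,\\[3pt]
\rho\,\dfrac{(q+1)(c+1)-(\beta+1)\phi(z)}{\beta(\beta-q)} & \text{if } z\notin C,\ \phi(z)\geq1.
\end{cases}
\end{equation}
In particular $\|E\chi\|^2=\rho(c+1)(1-c/\beta)$, whence the Delsarte bound $c\leq\beta$. If $c=\beta$, then $E\chi=0$, so $\phi$ takes only the values $0$ and $q+1$.

The next lemma is the formula of Gavrilyuk and Koolen for triple intersection numbers, after the substitution $|N(x)\cap N_2(y)\cap N_2(z)|=b_1-w+(B_x^2)_{yz}$.

\begin{lemma}[{\cite[Theorem 3.3]{GK15}, \cite[Section 3.1]{GK}}]\label{triple}
For $y,z\in N(x)$ and $2\leq i\leq D-1$, the order of $N_i(x)\cap N_{i+1}(y)\cap N_{i+1}(z)$ is
\[
\frac{b_2\cdots b_i}{c_2\cdots c_i}\Bigl(b_1-[i]\bigl(w-(B_x^2)_{yz}\bigr)+q[i]([i]-1)\bigl(1-(B_x)_{yz}\bigr)\Bigr).
\]
\end{lemma}

\begin{lemma}[{\cite[Theorems 4.4.3 and 4.4.4]{BCN}}]\label{mult}
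If $\theta_1$ has multiplicity $m_1<k$, then $-q$ is an eigenvalue of $B_x$ with multiplicity at least $k-m_1$.
\end{lemma}

\subsection{Partial linear spaces and local characterizations}
In a \emph{partial linear space}, two distinct points lie on at most one line. Distances are measured in its \emph{point graph}, where two points are adjacent if they are collinear. We use two known characterizations of the Grassmann graphs.

\begin{theorem}[Ray-Chaudhuri and Sprague {\cite{RS}, \cite[Theorem 9.3.9]{BCN}}]\label{rs}
Consider a finite partial linear space with a connected point graph, and an integer $q\geq2$, such that:
\begin{enumerate}[(1)]
\item lines have at least $q^2+q+1$ points, and points lie on more than $q+1$ lines;
\item a point at distance $1$ from a line is collinear with exactly $q+1$ of its points;
\item if two points $p,p'$ are at distance $2$, then exactly $q+1$ lines through $p$ are at distance $1$ from $p'$.
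\end{enumerate}
Then $q$ is a prime power and the point graph is a Grassmann graph over $\mathbb F_q$.
\end{theorem}

\begin{theorem}[Numata, Cohen and Cooperstein {\cite[Theorem 9.3.8]{BCN}}]\label{ncc}
Suppose that, in a connected non-complete graph, every $\mu$-graph is an $s\times t$ grid with $s,t\geq2$, and the common neighbors of any three pairwise non-adjacent vertices are pairwise non-adjacent. Then the graph is a Grassmann graph, a Johnson graph, or one of certain quotients of Johnson graphs. In the last two cases the $\mu$-graphs are quadrangles.
\end{theorem}

\section{Large cliques}

The first two lemmas take the place of the Bose--Laskar argument in \cite{M,KLG}. For a graph $H$, let $\nu(H)$ be the number of ordered pairs of distinct non-adjacent vertices.

\begin{lemma}\label{nonedges}
Let $H$ be a graph on $h$ vertices in which two non-adjacent vertices have at most $e$ common neighbors. Let $t\geq e$ be a real number such that all cliques of $H$ have order at most $t$. Then $\nu(H)\geq 2(t-e)(h-t)$.
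\end{lemma}

\begin{proof}
We may assume $h>t$. Let $m_u$ be the number of vertices neither equal nor adjacent to $u$. If $u$ and $u'$ are distinct and non-adjacent, then
\begin{equation}\label{mm}
m_u+m_{u'}\geq h-e .
\end{equation}
Hence the vertices with $m_u<(h-e)/2$ lie in a maximal clique $C$, say of order $c\leq t$. A vertex outside $C$ is non-adjacent to some vertex of $C$, and so has at most $e$ neighbors in $C$.

If $c\leq (h+e)/2$, then summing $m_u$ outside and inside $C$ gives
\[
\nu(H)\geq(h-c)\Bigl(\frac{h-e}2+\max(c-e,0)\Bigr)\geq\frac{(h-e)^2}2\geq 2(t-e)(h-t).
\]
If $c>(h+e)/2$, then $\nu(H)\geq 2(c-e)(h-c)\geq 2(t-e)(h-t)$.
\end{proof}

\begin{lemma}\label{edge}
Let $xy$ be an edge of $G$, and let $t\geq e$ be such that all cliques containing $x$ and $y$ have order at most $t+1$. Then
\begin{enumerate}[(1)]
\item $eb_1\geq 2(t-e)(w-t)$;
\item $eb_1(2t-e-1)\geq 2(t-e)(w-1)(w-t)$.
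\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the subgraph induced on $N(x)\cap N[y]$. It has $w$ vertices and satisfies the hypotheses of Lemma \ref{nonedges}. Define $m_u$ as above. Since the local graph is regular, $u\in H$ has exactly $m_u$ neighbors in $N(x)\setminus H$. Each of the $b_1$ vertices of this set has at most $e$ neighbors in $H$. Hence $\nu(H)\leq eb_1$, and (1) follows.

For $u\in H\setminus\{y\}$, let $H_u$ be induced on $H\cap N[u]$. Two non-adjacent vertices of $H$ lie together in at most $e-1$ of the graphs $H_u$, since $y$ is one of their common neighbors. Applying Lemma \ref{nonedges} to each $H_u$, we get
\[
(e-1)\nu(H)\geq 2(t-e)\sum_{u\neq y}(w-m_u-t)=2(t-e)\bigl((w-1)(w-t)-\nu(H)\bigr).
\]
Together with $\nu(H)\leq eb_1$, this gives (2).
\end{proof}

Call a maximal clique of $G$ a \emph{line} if its order is greater than $(w+e)/2+1$. The next proof uses the familiar idea of comparing the numbers of points and lines (cf.\ \cite[Section 9]{DKT}).

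\begin{lemma}\label{lines}
If every edge of $G$ lies on a line, then $q$ is a prime power and $G$ is a Grassmann graph over $\mathbb F_q$.
\end{lemma}

\begin{proof}
Two distinct maximal cliques through an edge cover at most $w+1$ vertices and share at most $c_2=e+1$. So every edge lies on exactly one line. Let $\mathcal L$ be the set of lines, let $s_x$ be the number of lines through $x$, and let $Q$ be the point-line incidence matrix. Then $QQ^{\top}=A+\operatorname{diag}(s_x)$. By the Delsarte bound, $s_x\geq r$, with equality if and only if all lines through $x$ have order $\beta+1$. Put $S=\{x: s_x>r\}$.

If $Q^{\top}f=0$, then
\[
f^{\top}(A+rI)f+\sum_x(s_x-r)f_x^2=0 .
\]
Both terms are non-negative, so $f$ lies in the image of $E$ and vanishes on $S$. The principal submatrix of $E$ on $S$ has trace $\rho|S|$ and eigenvalues in $[0,1]$, so its rank is at least $\rho|S|$. As $E$ has rank $\rho|V|$, we obtain
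\begin{equation}\label{rank}
|V|-|\mathcal L|\leq\dim\ker Q^{\top}\leq\rho\,(|V|-|S|).
\end{equation}
On the other hand,
\[
|V|-|\mathcal L|=\sum_{x\in V}\Bigl(1-\sum_{L\ni x}\frac1{|L|}\Bigr).
\]
The term for $x\notin S$ equals $\rho$. Every line $L$ satisfies $|L|(|L|-1)>w^2/4\geq q(r-1)\beta\geq k$, so $\sum_{L\ni x}1/|L|<\sum_{L\ni x}(|L|-1)/k=1$. Thus the terms for $x\in S$ are positive, and \eqref{rank} forces $S=\varnothing$.

Now all lines have $\beta+1$ points, and all points lie on $r$ lines. Condition (2) of Theorem \ref{rs} holds by \eqref{Echi}, and condition (3) follows from it because $c_2=(q+1)^2$. So Theorem \ref{rs} applies.
\end{proof}

\section{An inequality for cliques}

\begin{theorem}\label{ineq}
Let $C$ be a clique of $G$ of order $c+1\geq 2$ such that every vertex outside $C$ has at most $\Phi$ neighbors in $C$. Put
\begin{gather*}
X=qr\rho\,(c+1)\Bigl(1-\frac c\beta\Bigr),\qquad P=\bigl(q+(c+1)\gamma\bigr)(r+c),\\
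Z=\frac{(\beta+1)(w-c)(c+1-\Phi)}{\beta(\beta-q)}-(r-1)\Bigl(q-1+\frac{c+q}\beta\Bigr).
\end{gather*}
Then, for all real $a,b\geq0$,
\[
(1-2a)X+a^2P+b^2qc(r-1)\geq 2(a+b)\rho cZ .
\]
\end{theorem}

\begin{proof}
Let $\xi_x$ $(x\in V)$ be vectors with Gram matrix $A+rI$. By Lemma \ref{reps}(1), the vectors $\hat x\otimes\xi_x$ have Gram matrix $\gamma(A+rI)+qrI$. Let $\chi$ be the characteristic vector of $C$, let $f=E\chi$, and define
\[
\mathbf p=\sum_{v\in V}f_v\,\hat v\otimes\xi_v,\qquad
\mathbf s=\sum_{x\in C}\hat x\otimes\xi_x,\qquad
\mathbf t=\frac1{c+1}\sum_{x,y\in C}\hat x\otimes\xi_y .
\]
Since $(A+rI)f=0$ and $f^{\top}f=f^{\top}\chi$, we have $\|\mathbf p\|^2=\langle\mathbf p,\mathbf s\rangle=X$. A direct computation gives $\|\mathbf t\|^2=\langle\mathbf s,\mathbf t\rangle=P$ and $\|\mathbf s-\mathbf t\|^2=qc(r-1)$.

It remains to estimate
\[
Y=\langle\mathbf p,\mathbf t\rangle=\frac1{c+1}\sum_{v\in V}f_v\,\bigl((A+rI)\chi\bigr)_v\,\Bigl\langle\hat v,\sum_{x\in C}\hat x\Bigr\rangle .
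\]
The middle factor is $r+c$ on $C$ and $\phi(v)$ outside $C$. As $f^{\top}(A+rI)\chi=0$, we may subtract the constant $(c+1)(\gamma-1)+1$ from the last factor. That factor then becomes $c+q$ for $v\in C$, and $\phi(v)-1$ for $v\notin C$ with $\phi(v)\geq1$. Counting common neighbors of pairs in $C$ gives
\[
\sum_{v\notin C}\phi(v)(\phi(v)-1)=(c+1)c(w-c).
\]
Using \eqref{Echi} and $\phi\leq\Phi$, we obtain
\[
\frac Y\rho\geq\Bigl(1-\frac c\beta\Bigr)(r+c)(c+q)+\frac{c(w-c)\bigl((q+1)(c+1)-(\beta+1)\Phi\bigr)}{\beta(\beta-q)}=\frac X\rho+cZ,
\]
where the equality uses $w=\beta+q(r-1)$. The theorem now follows from
\[
0\leq\|\mathbf p-a\mathbf t+b(\mathbf s-\mathbf t)\|^2=(1-2a)X+a^2P+b^2qc(r-1)-2(a+b)(Y-X).\qedhere
\]
\end{proof}

\begin{lemma}\label{gap}
Let $q=2$ and $\beta\geq 8r+6$. Then every maximal clique of order at least $\frac72(r+1)+1$ is a line.
\end{lemma}

\begin{proof}
Here $e=8$ and $w=\beta+2r-2$, and either $r=7$ or $r\geq15$. Suppose that $C$ is a maximal clique of order $c+1$ with
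\begin{equation}\label{range}
\tfrac72(r+1)\leq c\leq\tfrac12\beta+r+3 .
\end{equation}
From $\theta_1<(r-1)\beta/2$ we get $\gamma<2(r-1)/(r+1)$. The first claim is proved by a Gram matrix computation of the kind used in \cite[Section 3]{LK}.

\begin{claim}
Every vertex outside $C$ has at most $8$ neighbors in $C$.
\end{claim}

\begin{proof}
By maximality, a vertex $z\notin C$ has at most $c_2=9$ neighbors in $C$. Suppose that it has $9$, and put $h=c+1$. The vectors $\hat x$ $(x\in C)$ have Gram matrix $2I+\gamma J$. Projecting $\hat z$ onto their span gives
\[
\gamma+2\geq\frac{9(h-9)}{2h}+\frac{((\gamma-1)h+9)^2}{h(\gamma h+2)},
\]
which simplifies to $(\gamma+2)h\leq49\gamma+26$. Hence $h<31-18/r$. This contradicts \eqref{range}, which gives $h\geq29$ for $r=7$ and $h\geq57$ for $r\geq15$.
\end{proof}

Put $(\sigma,\tau)=(9/8,\,8/5)$ if $r=7$, and $(\sigma,\tau)=(8/7,\,16/7)$ if $r\geq15$. Then $1/\rho\leq\sigma$ and $\gamma/\rho\leq\tau$. For $r=7$, the latter inequality reads
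\[
\frac{(6\beta-14)(\beta+1)}{(4\beta+7)(\beta-6)}\leq\frac85,
\]
that is, $\beta^2-48\beta-133\geq0$, and this holds as $\beta\geq62$.

Apply Theorem \ref{ineq} with $\Phi=8$, $a=1/4$, $b=1/2$, and multiply by $16/(\rho c)$. We obtain $F(c):=24Z-U_1-U_2\leq0$, where
\begin{align*}
Z&=\frac{(\beta+1)(\beta+2r-2-c)(c-7)}{\beta(\beta-2)}-(r-1)\Bigl(1+\frac{c+2}\beta\Bigr),\\
U_1&=16r\Bigl(1+\frac1c\Bigr)\Bigl(1-\frac c\beta\Bigr),\\
U_2&=\bigl(2\sigma+(c+1)\tau\bigr)\Bigl(1+\frac rc\Bigr)+8(r-1)\sigma .
\end{align*}
The function $F$ is concave for real $c>0$. So we reach a contradiction once we show that it is positive at both ends of the interval \eqref{range}.

\begin{claim}
$F(c)>0$ for $c=\frac72(r+1)$.
\end{claim}

\begin{proof}
With $d=c-2r+2>3$, the fraction
\[
\frac{(\beta+1)(\beta-d)}{\beta(\beta-2)}=1-\frac{(d-3)\beta+d}{\beta(\beta-2)}
\]
increases with $\beta$. The other terms of $F$ that involve $\beta$ add up to
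\[
-\bigl(24(r-1)(c+2)-16r(c+1)\bigr)/\beta,
\]
which increases too. So we may take $\beta=8r+6$.

If $r=7$, then $\beta=62$ and $c=28$, and we find $24Z>178.9$, $U_1<63.62$ and $U_2<114.82$. Thus $F(c)>0$.

If $r\geq15$, then
\[
\frac Z{r-1}\geq\frac72\cdot\frac{13r+1}{16r+8}-1-\frac{7r+11}{16r+12}>1.305,
\]
since the middle expression increases with $r$. Moreover $c\geq56$, $c/\beta\geq7/16$ and $r/c\leq2/7$, so $U_1<9.17r$ and $U_2<19.43r+7.1$. Hence $F(c)>2.7r-38.4>0$.
\end{proof}

\begin{claim}
$F(c)>0$ for $c=\frac12\beta+r+3$.
\end{claim}

\begin{proof}
Using $(\beta+1)/(\beta-2)>1+3/\beta$ and $\beta>8r$, we get
\begin{align*}
Z&\geq\Bigl(\frac\beta2+r-4\Bigr)\Bigl(\frac12+\frac{2r-7}{2\beta}\Bigr)-(r-1)\Bigl(\frac32+\frac{r+5}\beta\Bigr)\\
&=\frac\beta4-\frac r2-\frac94-\frac{23r-38}{2\beta},
\end{align*}
and so $24Z>6\beta-12r-89$. Also $U_1\leq8r$ and $r/c<1/5$.

If $r=7$, then $U_2<0.96\beta+78$, so $F(c)>5.04\beta-307>0$. If $r\geq15$, then $U_2<1.4\beta+12r+5$, so $F(c)>4.6\beta-32r-94\geq4.8r-66.4>0$.
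\end{proof}

This completes the proof of Lemma \ref{gap}.
\end{proof}

\section{Uniqueness of $J_q(n,D)$ for $n\geq2D+2$}

\begin{theorem}\label{main1}
Let $G$ be a distance-regular graph with classical parameters $(D,q,q,\beta)$, where $D\geq3$, $q\geq2$ and $\beta\geq[D+3]-1$. Then $q$ is a prime power, $\beta=[n-D+1]-1$ for some integer $n\geq2D+2$, and $G$ is isomorphic to $J_q(n,D)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lines}, it suffices to show that every edge lies on a line. The value of $\beta$ is then read off from the diameter and the valency. Note that $\beta\geq q^3r+q^2+q$.

Let $q\geq3$. Then $q^3\geq2q(q+1)$ and $q^3+q^2+q\geq2e$, so $\beta\geq2q(q+1)(r-1)+2e$. Therefore
\[
(w-e)^2\geq\beta\bigl(\beta+2q(r-1)-2e\bigr)\geq2e(r-1)\beta>2eb_1 .
\]
So the inequality in Lemma \ref{edge}(1) fails for $t=(w+e)/2$, and every edge lies on a line.

Let $q=2$, so that $\beta\geq8r+6$. For the integer $t=(7r+5)/2$, the inequality in Lemma \ref{edge}(2) reads
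\[
8(r-1)(7r-4)(\beta-2)\geq(7r-11)(w-1)(w-t).
\]
Since $w-t=\beta-2-(3r+5)/2$, the quotient $(w-1)(w-t)/(\beta-2)$ increases with $\beta$. For $\beta=8r+6$, the right-hand side exceeds the left-hand side by
\[
\tfrac12\bigl(14r^3+13r^2-504r-355\bigr),
\]
which is positive for $r\geq7$. So the inequality fails for all $\beta\geq 8r+6$. Hence every edge lies in a maximal clique of order at least $t+2=\frac72(r+1)+1$. By Lemma \ref{gap}, this clique is a line.
\end{proof}

\section{Uniqueness of $J_q(2D,D)$}

In this section $\beta=[D+1]-1=qr$. Put $R=r-1=q[D-1]$. Then
\[
k=qr^2,\qquad w=q(2R+1),\qquad b_1=qR^2,\qquad b_2=q(R-q)^2 .
\]
The multiplicity of $\theta_1$ is $m_1=[2D]-1=k-R^2$ (see \cite[Section 2.4]{GK}). For a vertex $x$, define
\[
M_x=\frac1{qR}\bigl(B_x^2-q(R-1)B_x-2qJ\bigr).
\]
With $m(x,y,z)=w-(B_x^2)_{yz}$, its entries are
\begin{equation}\label{entries}
M_x(y,z)=
\begin{cases}
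1-m(x,y,z)/(qR)&\text{if } z\in N[y],\\[2pt]
\bigl((B_x^2)_{yz}-2q\bigr)/(qR)&\text{otherwise.}
\end{cases}
\end{equation}
If $x,y,z$ form a triangle, then $m(x,y,z)=w+1-|N[x]\cap N[y]\cap N[z]|$ is symmetric in $x,y,z$. For $v\in N_2(x)$, let $\mathbf c_v$ and $\mathbf b_v$ be the characteristic vectors of $N(x)\cap N(v)$ and $N(x)\cap N_3(v)$, indexed by $N(x)$.

The local spectrum and the divisibility in the next lemma come from \cite[Section 4]{GK}. We give a proof because we also need (2) and (3).

\begin{lemma}\label{local}
Let $x$ be a vertex of $G$ and let $v\in N_2(x)$.
\begin{enumerate}[(1)]
\item The eigenvalues of $B_x$ on $\one^\perp$ lie in $\{-q,0,qR\}$, and $M_x/q$ is the orthogonal projection onto the image of $B_x$.
\item $\mathbf b_v$ is orthogonal to the kernel of $B_x$.
\item $B_x\mathbf c_v=(q+1)(\one-\mathbf b_v)+qM_x\mathbf c_v$.
\item If $x,y,z$ form a triangle, then $[D-1]$ divides $m(x,y,z)$.
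\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=B_x$. With sums taken over $v\in N_2(x)$, direct counting gives
\[
\sum\mathbf c_v\mathbf c_v^{\top}=b_1I+wB+e(J-B)-B^2,\qquad\sum\mathbf c_v\mathbf b_v^{\top}=b_2(J-B),
\]
and Lemma \ref{triple} with $i=2$ gives $\sum\mathbf b_v\mathbf b_v^{\top}$. So a unit vector $h\perp\one$ with $Bh=\eta h$ satisfies
\begin{align}
\sum\langle h,\mathbf c_v\rangle^2&=qR^2+q(2R-q-1)\eta-\eta^2,\notag\\
\sum\langle h,\mathbf c_v\rangle\langle h,\mathbf b_v\rangle&=-b_2\eta,\label{cb}\\
\sum\langle h,\mathbf b_v\rangle^2&=\frac{b_2}{q+1}\,\eta(\eta-q^2).\label{bb}
\end{align}
Combining these three equations, we get
\begin{equation}\label{square}
\sum\bigl\langle h,(q+1)\mathbf b_v+(\eta-q^2)\mathbf c_v\bigr\rangle^2=(q^2-\eta)(\eta+q)(\eta-qR)^2 .
\end{equation}
Hence $-q\leq\eta\leq q^2$ or $\eta=qR$. Equations \eqref{cb} and \eqref{bb} exclude $0<\eta\leq q^2$. Thus $\eta(\eta-qR)\geq0$ for all eigenvalues $\eta$ on $\one^\perp$.

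Since $\operatorname{tr}B=k$ and $\operatorname{tr}B^2=kw$, the sum of $\eta(\eta-qR)$ over these eigenvalues is $(k-w)(w-qR)=q^2rR^2$. By Lemma \ref{mult}, the eigenvalue $-q$ alone contributes at least this much. So all other eigenvalues on $\one^\perp$ are $0$ or $qR$. The matrix $M_x$ acts as $q$ on $\one$ and on the eigenspaces for $-q$ and $qR$, and as $0$ on the kernel of $B$. This proves (1).

Statement (2) is \eqref{bb} for $\eta=0$. The two sides of (3) have the same inner product with every eigenvector $h\perp\one$: use \eqref{square} if $\eta\in\{-q,qR\}$, and (2) if $\eta=0$. They also have the same sum of entries, because $wc_2=(q+1)(k-b_2)+q^2c_2$. This proves (3).

Finally, for a triangle and $i=D-1$, the number in Lemma \ref{triple} equals $q^{D^2-1}-q^{D^2-4}m(x,y,z)/[D-1]$. It is an integer, and $[D-1]$ is coprime to $q$, so (4) follows.
\end{proof}

\begin{lemma}\label{coedge}
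Two non-adjacent vertices of a local graph of $G$ have exactly $2q$ common neighbors in it.
\end{lemma}

\begin{proof}
Fix an edge $xy$, and put $W=N(x)\setminus N[y]$ and $W'=N(y)\setminus N[x]$. Define a vector $f$ indexed by $V$ as follows:
\[
f_v=M_x(y,v)\ \ (v\in W),\qquad f_v=-M_y(x,v)\ \ (v\in W'),\qquad f_v=0\ \text{ otherwise}.
\]
By \eqref{entries}, it suffices to show that $f$ vanishes on $W$.

\begin{claim}
$Af=-rf$.
\end{claim}

\begin{proof}
Let $v\in W$, and let $\Sigma$ be the sum of $M_x(y,u)=M_y(x,u)$ over all $u\in N(x)\cap N(y)\cap N(v)$. The $(v,y)$-entry of $B_xM_x=qB_x$ gives
\[
\Sigma+f_v+\sum_{u\in W\cap N(v)}f_u=0 .
\]
Next apply Lemma \ref{local}(3) with base vertex $y$ to $v\in N_2(y)$, and take the entry at $x$. By \eqref{entries}, the vertices $x,y,v$ have $2q+qRf_v$ common neighbors. So this entry reads
\[
1+2q+qRf_v=q+1+q\Bigl(1+\Sigma-\sum_{u\in W'\cap N(v)}f_u\Bigr).
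\]
Eliminating $\Sigma$ gives $(Af)_v=-(R+1)f_v=-rf_v$. By symmetry the same holds for $v\in W'$. Hence $f^{\top}(A+rI)f=0$, and the claim follows because $A+rI$ is positive semidefinite.
\end{proof}

Let $A_3$ be the distance-$3$ matrix of $G$. By the claim, $A_3f=k_3u_3f$, and $u_3\neq0$ by Lemma \ref{reps}(2). Let $h$ be the column of $qI-M_x$ at $y$, extended by zeros outside $N(x)$. This column lies in the kernel of $B_x$, so $A_3h$ vanishes on $N_2(x)$ by Lemma \ref{local}(2). It also vanishes on $N(x)$, since any two neighbors of $x$ are at distance at most $2$. As $f$ is supported on $N(x)\cup N_2(x)$, we conclude that
\[
0=\langle A_3h,f\rangle=k_3u_3\langle h,f\rangle=-k_3u_3\sum_{v\in W}f_v^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{grid}
Every local graph of $G$ is the $q$-clique extension of the $r\times r$ grid.
\end{lemma}

\begin{proof}
Let $y\in N(x)$ and $H=N(x)\cap N[y]$. For $u\in H$ put $g_u=M_x(y,u)$, and let $m_u=|H\setminus N[u]|=m(x,y,u)$, so that $g_u=1-m_u/(qR)$. By Lemma \ref{coedge}, the row of $M_x$ at $y$ vanishes outside $H$. Comparing $M_x\one=q\one$ with the $(u,y)$-entry of $B_xM_x=qB_x$, we find
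\begin{equation}\label{zero}
\sum_{u'\in H\setminus N[u]}g_{u'}=0\qquad(u\in H).
\end{equation}

Let $u,u'\in H$ be distinct and non-adjacent. They have at most $2q$ common neighbors in $H$, so, as in \eqref{mm},
\[
m_u+m_{u'}\geq w-2q=2qR-q .
\]
The numbers $m_u$, $m_{u'}$ and $2qR$ are multiples of $[D-1]$, and $[D-1]>q$. Hence $m_u+m_{u'}\geq2qR$, that is, $g_u+g_{u'}\leq0$. By \eqref{zero}, the sum of $g_u+g_{u'}$ over all such pairs is zero. So $g_{u'}=-g_u$ for every such pair, and \eqref{zero} becomes $m_ug_u=0$. Thus $g_u\in\{0,1\}$.

We have shown that $M_x$ is a symmetric $(0,1)$-matrix with unit diagonal and row sums $q$. Its $(y,u)$-entry is $1$ exactly when $y$ and $u$ have the same closed neighborhood in the local graph. So the local graph is the $q$-clique extension of a graph on $r^2$ vertices, with adjacency matrix $B'-I$, say. The definition of $M_x$ gives
\[
(B')^2=RI+(R-1)B'+2J .
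\]
This graph is therefore strongly regular with parameters $(r^2,2r-2,r-2,2)$. As $r\geq7$, it is the $r\times r$ grid by Shrikhande's theorem \cite{S}.
\end{proof}

\begin{theorem}\label{main2}
Let $G$ be a distance-regular graph with classical parameters $(D,q,q,[D+1]-1)$, where $D\geq3$ and $q\geq2$. Then $q$ is a prime power and $G$ is isomorphic to $J_q(2D,D)$.
\end{theorem}

\begin{proof}
We finish as in \cite{GK}, by checking the hypotheses of Theorem \ref{ncc}. By Lemma \ref{grid}, no local graph contains an induced $K_{1,3}$. So three pairwise non-adjacent vertices cannot have two adjacent common neighbors.

Again by Lemma \ref{grid}, every $\mu$-graph is locally the disjoint union of two cliques of order $q$. It is therefore the line graph of a triangle-free $(q+1)$-regular graph. The latter has $c_2=(q+1)^2$ edges, hence $2(q+1)$ vertices, and so it is $K_{q+1,q+1}$ by Mantel's theorem. Thus every $\mu$-graph is the $(q+1)\times(q+1)$ grid, which is not a quadrangle. By Theorem \ref{ncc}, $G$ is a Grassmann graph, and its intersection numbers identify it as $J_q(2D,D)$.
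\end{proof}

Theorems \ref{main1} and \ref{main2}, together with the twisted Grassmann graphs \cite{DK}, give the result stated in the introduction.

\begin{corollary}\label{final}
Let $q$ be a prime power, $D\geq3$ and $n\geq2D$. The Grassmann graph $J_q(n,D)$ is determined by its intersection numbers if and only if $n\neq2D+1$.
\end{corollary}

\begin{remark}
We do not determine whether the Grassmann graph and the twisted Grassmann graph are the only distance-regular graphs with the intersection numbers of $J_q(2D+1,D)$. Neither of our arguments reaches this case. By Lemma \ref{lines}, some edges of the twisted Grassmann graph lie on no line, and Lemma \ref{local} depends on the equality $\beta=qr$.
\end{remark}

\end{document}
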